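\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{ldt}{Local Disjunction Theorem}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\def\x{\times}
\def\but{\setminus}
\def\R{\mathbb{R}}
\def\P{\mathcal{P}}
\def\Sr{\mathfrak{S}_r}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{MAPS OF POLYHEDRA WITHOUT $r$-FOLD POINTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $r$ is not a prime power and $k\ge2$, then every compact $(r-1)k$-dimensional polyhedron admits
a PL map to $\R^{rk}$ under which each point has fewer than $r$ preimages.
This answers the polyhedral case of a question of Gromov.
Earlier results remove only those $r$-fold points whose preimages lie in pairwise disjoint simplices.

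For every $r\ge3$ we find a complete obstruction to the existence of such a map.
If $r$ is a prime power, it is strictly stronger than the deleted product obstruction, and the existence problem is
NP-complete.
\end{abstract}

\maketitle

\section{Introduction}

An {\it $r$-embedding} of a finite simplicial complex $K$ in $\R^d$ is a continuous map $f\colon K\to\R^d$ with no
{\it $r$-fold points}, that is, with no points having $r$ or more preimages.
An {\it almost $r$-embedding} is only required to satisfy $f(\sigma_1)\cap\dots\cap f(\sigma_r)=\varnothing$ for pairwise
disjoint simplices $\sigma_1,\dots,\sigma_r$.
It may still have {\it local} $r$-fold points, two of whose preimages lie in intersecting simplices.
We consider the critical dimensions $\dim K=(r-1)k$ and $d=rk$, in which a generic map has finitely many $r$-fold points.

For $r=2$ and $k\ge3$ a complex embeds if and only if it almost embeds, by the work of van Kampen, Shapiro and Wu
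(see \cite{FKT}).
If $r$ is a prime power, then by Sarkaria \cite{Sa} and Volovikov \cite{Vo} the $(r-1)k$-skeleton of the
$(rk+2)(r-1)$-simplex has no almost $r$-embedding in $\R^{rk}$.
Gromov asked whether for all other $r$ every compactum of dimension $(r-1)k$ has an $r$-embedding in $\R^{rk}$;
see \cite[2.9]{Gr} and \cite[\S3]{AMSW}.

Mabillard and Wagner \cite{MW} proved that for $k\ge3$ the existence of an {\it almost} $r$-embedding is decided by an
equivariant cohomology class of the $r$-fold deleted product of $K$, and so can be tested in polynomial time.
Avvakumov, Mabillard, Skopenkov and Wagner \cite{AMSW} extended this to $k=2$, $r\ge3$.
By a theorem of \"Ozaydin \cite{Oz} the class vanishes unless $r$ is a prime power.
These results suffice to disprove the topological Tverberg conjecture (see \cite{BFZ}), but they leave open whether
local $r$-fold points can be removed too.

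We show that for $r\ge3$ and $k\ge2$ this is always possible if and only if $r$ is not a prime power
(Theorems \ref{t2} and \ref{t3}).
Both directions use a criterion for $r$-embeddability (Theorem \ref{t1}), in which one must choose which points of $K$
are to have the same image as each vertex.
For prime powers this choice makes the problem NP-complete (Theorem \ref{t4}).

\section{The obstruction}

Throughout the paper,
\[r\ge3,\qquad k\ge2,\qquad m=(r-1)k,\qquad d=rk,\qquad n=rm=(r-1)d.\]
In particular, $4\le m\le d-2$.
Let $K$ be a finite simplicial complex of dimension at most $m$.
By a {\it facet} we mean an $m$-simplex, and by a {\it fiber} of a map, a nonempty preimage of a point.

A {\it pattern} on $K$ is a finite family $\P$ of pairwise disjoint nonempty finite subsets of $K$ whose union contains
all the vertices.
Let $X_\P$ be the union of those cells $\sigma_1\x\dots\x\sigma_r$ of $K^r$ for which
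\begin{itemize}
\item $\sigma_i$ and $\sigma_j$ have no common edge when $i\ne j$, and
\item no member of $\P$ meets all of $\sigma_1,\dots,\sigma_r$.
\end{itemize}
The {\it trivial} pattern consists of the vertices taken one at a time.
We denote its complex by $X=X(K)$; thus $X_\P\subset X$ for every $\P$.
The symmetric group $\Sr$ acts on $X$ by permuting the factors.
Equal factors of a cell of $X$ must be vertices.
Hence the stabilizer of a cell fixes it pointwise, and the cells of dimensions $n$ and $n-1$ are permuted freely.

\begin{example}
The {\it deleted product} of $K$ consists of the cells with pairwise disjoint factors, and is contained in $X$.
If the same definitions are made for $r=2$, the two complexes coincide.
For $r\ge3$ the complex $X$ also contains, for instance, the cells in which $\sigma_1\cap\sigma_2$ is a vertex $v$ and
all other pairs of factors are disjoint.
The action is not free at the points $(v,v,x_3,\dots,x_r)$ of such a cell.
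\end{example}

Let $V=\{(y_1,\dots,y_r)\in(\R^d)^r\mid\sum y_i=0\}$, an $n$-dimensional representation of $\Sr$.
A map $f\colon K\to\R^d$ yields an equivariant map $\tilde f\colon K^r\to V$, the composition of $f^r$ with the orthogonal
projection.
The zeros of $\tilde f$ are the tuples with $f(x_1)=\dots=f(x_r)$.

Given a pattern $\P$, call a PL map $f\colon K\to\R^d$ with finite fibers {\it generic} if
\begin{enumerate}
\item[(G1)] every member of $\P$ is a fiber;
\item[(G2)] the members of $\P$ and all fibers with more than one point lie in a subpolyhedron $\Sigma$ of dimension at
most $m-2$;
\item[(G3)] every fiber that meets the $1$-skeleton of $K$ is a single point or a member of $\P$;
\item[(G4)] apart from members of $\P$, only finitely many fibers have $r$ or more points, and each of these consists of
exactly $r$ points, all interior to facets.
\end{enumerate}

\begin{lemma}\label{l1}
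Every continuous map $K\to\R^d$ that is constant on each member of $\P$ can be approximated by generic maps.
If $f$ is generic, then every zero of $\tilde f$ in $X_\P$ consists of $r$ distinct points and is interior to an $n$-cell.
\end{lemma}

\begin{proof}
Let $\bar K$ be obtained from $K$ by shrinking each member of $\P$ to a point.
Triangulate it by the image of a fine subdivision of $K$, so that these points are vertices.
Approximate the induced map of $\bar K$ by one that is linear and injective on each simplex.
Then slightly perturb the images of the vertices of the barycentric subdivision $\bar K'$, and extend linearly over the
simplices of $\bar K'$.
The resulting map $f$ is still injective on each simplex of $\bar K$.

Thus distinct points $x_1,\dots,x_s$ of one fiber are interior to distinct simplices of $\bar K$.
For any points with the latter property, the vectors of barycentric coordinates in $\bar K'$ are linearly independent.
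Indeed, if the points are ordered by the dimensions of these simplices, their coordinates at the barycenters of these
simplices form a triangular matrix with nonzero diagonal.
So $f(x_1)=\dots=f(x_s)$ amounts to $(s-1)d$ independent linear conditions on the images of the vertices.
Consequently, for almost every perturbation, the tuples of distinct points of one fiber that lie in given open simplices
$\beta_1,\dots,\beta_s$ of $\bar K'$ form a convex polyhedral set of dimension at most $\sum\dim\beta_i-(s-1)d$.
Taking $s=2$ gives (G1)--(G3), and taking $s=r$ and $s=r+1$ gives (G4).

If $(x_1,\dots,x_r)\in X_\P$ is a zero of $\tilde f$, then the fiber containing the $x_i$ is not a member of $\P$.
So no $x_i$ is a vertex, whence the $x_i$ are distinct, and (G4) applies.
\end{proof}

Let $Y\subset X$ be an $\Sr$-invariant subcomplex and let $H\subset\Sr$ be a subgroup.
Write $C^i_H(Y)=\Hom_H\big(C_i(Y),\,H_{n-1}(V\but0)\big)$, where $C_*$ denotes cellular chains.
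An $H$-map $\varphi\colon Y^{(n-1)}\to V\but0$ has an obstruction cochain $o(\varphi)\in C^n_H(Y)$, which records the
degree of $\varphi$ on the boundary of each $n$-cell.

\begin{lemma}\label{l2}
For any two $H$-maps $\varphi,\psi\colon Y^{(n-1)}\to V\but0$ we have $o(\varphi)-o(\psi)\in\delta C^{n-1}_H(Y)$.
\end{lemma}

\begin{proof}
It suffices to construct an $H$-homotopy between $\varphi$ and $\psi$ over $Y^{(n-2)}$, for then $o(\varphi)-o(\psi)$
is the coboundary of the difference cochain.
We proceed by induction over the cells.
Let $e$ be a cell of dimension at most $n-2$ whose stabilizer $H_e$ has $j$ orbits on $\{1,\dots,r\}$.
The space $V^{H_e}\but0$ is $\big((j-1)d-2\big)$-connected, so we need $\dim e\le(j-1)d-2$.

This is clear if $j=r$.
Otherwise some orbit has at least two elements.
The factors of $e$ indexed by such an orbit are one and the same vertex.
Therefore $\dim e\le(j-1)m$, and $j\ge2$ because the factors of $e$ have no common vertex.
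Since $m\le d-2$, the inequality follows.
\end{proof}

Define $o(Y)\in C^n_{\Sr}(Y)/\delta C^{n-1}_{\Sr}(Y)$ to be the class of $o(\varphi)$ for any equivariant map
$\varphi\colon Y^{(n-1)}\to V\but0$.
Such a map exists by Lemma \ref{l1}, applied to the trivial pattern, and its choice is immaterial by Lemma \ref{l2}.
Two properties are immediate:
\begin{enumerate}
\item[(O1)] if there is an equivariant map $Y\to V\but0$, then $o(Y)=0$;
\item[(O2)] if $o(Y)=0$ and every $n$-cell of $Y'$ lies in $Y$, then $o(Y')=0$.
\end{enumerate}

\section{Elimination}

\begin{theorem}\label{t1}
Let $r\ge3$, $k\ge2$, and let $K$ be a finite complex of dimension at most $(r-1)k$.
The following are equivalent:
\begin{enumerate}
\item[(a)] $K$ has an $r$-embedding in $\R^{rk}$;
\item[(b)] $K$ has a PL $r$-embedding in $\R^{rk}$;
\item[(c)] $o(X_\P)=0$ for some pattern $\P$ whose members have at most $r-1$ points each.
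\end{enumerate}
\end{theorem}

\begin{theorem}\label{t2}
If $r$ is not a prime power and $k\ge2$, then every finite complex of dimension at most $(r-1)k$ has a PL
$r$-embedding in $\R^{rk}$.
\end{theorem}

We use the $r$-fold Whitney trick in the following form \cite[Theorem 1.9]{AMSW}.
For $k\ge3$ it is due to Mabillard and Wagner \cite{MW}; a triple-point version was found independently by Melikhov
\cite{Me}.

\begin{ldt}
Let $D_1,\dots,D_r$ be PL $m$-balls, $B$ a PL $d$-ball, and $g\colon D_1\sqcup\dots\sqcup D_r\to B$ a PL map with
$g^{-1}(\partial B)=\bigsqcup\partial D_i$.
Suppose that $\bigcap g(\partial D_i)=\varnothing$ and that the algebraic intersection number of the $r$ balls, that is,
the degree of $\tilde g$ on $\partial(D_1\x\dots\x D_r)$, is zero.
Then there is a PL map $g'\colon\bigsqcup D_i\to B$ that agrees with $g$ on $\bigsqcup\partial D_i$ and satisfies
$\bigcap g'(D_i)=\varnothing$.%
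\footnote{In \cite{AMSW} the map is in general position. This is no restriction: a small perturbation of $g$ restricts
to a homotopy of the boundaries during which they have no common point, and this homotopy can be inserted in a collar.}
\end{ldt}

Fix a pattern $\P$, with no restriction on the sizes of its members.
Given a generic map, with its polyhedron $\Sigma$, a {\it spider} is a point $a\in K$, its {\it center}, together with
finitely many (possibly no) PL arcs issuing from $a$ and otherwise disjoint.
Each arc must lie, except possibly for $a$, in the interior of a facet, and must meet $\Sigma$ in a finite set.

\begin{lemma}\label{l3}
Let $f$ be generic, and let $\Gamma_1,\dots,\Gamma_s\subset K$ be disjoint sets, each of which is both a union of fibers of
$f$ and a finite disjoint union of spiders.
Then there are a PL map $g\colon K\to\R^d$ and disjoint PL $d$-balls $B_1,\dots,B_s$ such that
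\begin{enumerate}
\item[(i)] $g=f$ near $\Sigma\cup\bigcup\Gamma_j$, the fibers of $g$ that meet $\Sigma$ are fibers of $f$, and all other
fibers of $g$ have at most two points;
\item[(ii)] $g^{-1}(B_j)$ is a regular neighborhood of $\Gamma_j$ with frontier $g^{-1}(\partial B_j)$, and
$B_j\but g(\Gamma_j)$ contains no $r$-fold points and no images of members of $\P$;
\item[(iii)] each component of $g^{-1}(B_j)$ is PL homeomorphic to the cone over its frontier, by a homeomorphism that
fixes the frontier and sends the center of the spider to the apex.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_j$ be the cone over the graph $f(\Gamma_j)$ from a point $c_j\in\R^d$, these points being chosen in general
position.
Since $d>4$, the cones are embedded and disjoint.
If $C_j\but f(\Gamma_j)$ meets $f(K)$, then $c_j$ lies in the affine hull of a simplex of $f(\Gamma_j)$ and a simplex of
$f(K)$, which has dimension at most $m+2$.
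So for $k\ge3$ we have $f^{-1}(C_j)=\Gamma_j$, and we put $g=f$.

For $k=2$ there are finitely many extra points $y$ of intersection.
Each is a transverse intersection of an open triangle of some $C_j$ with a flat $m$-dimensional sheet of $f(K\but\Sigma)$.
Join each $y$ by a segment in its triangle to an interior point $y'\notin f(\Sigma)$ of the base of the triangle.
Choose the segments to be disjoint, so that they meet $f(K)$ only in their endpoints.
Now push the sheet through $y$ along the segment and slightly beyond $y'$.%
\footnote{Take affine coordinates with origin $y$ in which the triangle lies in $\R^2\x0$ and the sheet in $0\x\R^m$.
Replace $(0,\xi)$ by $\big((1+\varepsilon)\lambda(\xi)y',\,\xi\big)$, where $\lambda\colon\R^m\to[0,1]$ is a PL function
with small support and $\lambda(0)=1$.
The new sheet is embedded, and it meets $\R^2\x0$ only at the point $(1+\varepsilon)y'$, which is outside the triangle.}
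This removes $y$.
The moved sheet meets only the embedded sheet through $y'$, so only double points are created.
The resulting map $g$ satisfies (i), and $g^{-1}(C_j)=\Gamma_j$.

In either case, triangulate $K$ and $\R^d$ so that $g$ is simplicial, the $C_j$ are subcomplexes, and the centers of the
spiders, the $r$-fold points and the images of the members of $\P$ are vertices.
Let $B_j$ be the second barycentric derived neighborhood of $C_j$.
It is a ball since $C_j$ is collapsible \cite[Chapter 3]{RS}.
As $g$ is nondegenerate, $g^{-1}(B_j)$ is the second barycentric derived neighborhood of $\Gamma_j$, and (ii) follows.

The neighborhood of a spider is the union of the second derived stars of the barycenters of its simplices.
The star of the center is a cone.
The stars along an arc form a chain of $m$-balls in the interior of a facet, each attached to the union of the preceding
stars along an $(m-1)$-ball in its boundary.
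Attaching such a ball does not change the PL type of the triple (neighborhood, frontier, center).
This proves (iii).
\end{proof}

\begin{lemma}\label{l4}
If $Y\subset X_\P$ is an invariant subcomplex with $o(Y)=0$, then there is a generic map $f$ such that $\tilde f$ has no
zeros in $Y$.
\end{lemma}

\begin{proof}
We work with maps $f$ that are constant on the members of $\P$ and such that $\tilde f$ has no zeros in $Y^{(n-1)}$.
Let $o_f\in C^n_{\Sr}(Y)$ be the obstruction cochain of $\tilde f$.
A small perturbation of $f$ does not change $o_f$, and creates no zeros in a closed cell that had none.
So by Lemma \ref{l1} we may assume that $f$ is generic before each of the modifications below.

\smallskip
{\it Step 1: making $o_f$ zero.}
Let $\tau=\eta\x\sigma_2\x\dots\x\sigma_r$ be an $(n-1)$-cell of $Y$, where $\dim\eta=m-1$.
Let $u_\tau$ be a generator of the group of equivariant cochains supported on the orbit of $\tau$.
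These cochains generate $C^{n-1}_{\Sr}(Y)$, so it is enough to change $o_f$ by $\pm\delta u_\tau$, with either sign.

Let $O$ be the union of the interiors of $\eta$, of the facets containing $\eta$, and of $\sigma_2,\dots,\sigma_r$, with
the members of $\P$ removed.
It is open in $K$.
The open set $U=\R^d\but f(K\but O)$ is connected, and remains so when a polyhedron of dimension at most $m$ is removed
from it.
By (G2), $f^{-1}(U)$ meets $\eta$ and each $\sigma_i$.
We shall use a homotopy of $f$ that is supported in a compact subset of $f^{-1}(U)$ and keeps $f^{-1}(U)$ in $U$.
Every zero that it creates lies in $O^r$.
A cell of $X$ has at most one factor containing $\eta$, and has no repeated facets.
Hence the only open cells of $Y^{(n-1)}$ that meet $O^r$ are those in the orbit of $\tau$.
The difference cochain of the homotopy is therefore a multiple of $u_\tau$, and the coefficient is, up to a fixed sign,
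the algebraic number of zeros in $\tau\x I$.

Pick $z\in U\but f(K)$.
First deform $f$ on small balls in $\sigma_2,\dots,\sigma_r$, within $U\but f(\eta)$, to a PL map under which each
$\sigma_i$ passes through $z$ once, as a flat sheet, and these $r-1$ sheets are transverse.
This creates no zeros in $\tau$.
The polyhedron $Z=f(\sigma_2)\cap\dots\cap f(\sigma_r)$ is now a $k$-plane near $z$, and it misses $f(\eta)$.
Let $\Delta\subset U$ be a small $m$-ball that meets $Z$ only at $z$, transversally.
Next deform $f$ on a small ball in $\eta$: send out a feeler along a path in $U\but Z$ to $\partial\Delta$, and then
sweep it once across $\Delta$, so that the sphere $\partial\Delta$ is added to $f|_\eta$ with either orientation.
Extend this homotopy over a small neighborhood of the ball in $K$ by the homotopy extension property.
There is exactly one zero in $\tau\x I$; it is transverse, and its sign is at our disposal.

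\smallskip
{\it Step 2: removing the zeros.}
Now $o_f=0$.
Suppose that an $n$-cell $e=\sigma_1\x\dots\x\sigma_r$ of $Y$ contains zeros.
By Lemma \ref{l1} and (G4), the set $\bigcap f(\sigma_i)$ is finite, and each of its points has exactly $r$ preimages,
one in the interior of each $\sigma_i$.
Choose an arc in the interior of $\sigma_i$ that passes through these preimages and otherwise avoids $\Sigma$.
The union $\Gamma$ of the $r$ arcs is a union of fibers.

Lemma \ref{l3} gives a map $g$ and a ball $B$ whose preimage consists of $m$-balls $D_i$ in the interiors of the
$\sigma_i$.
Since $r\ge3$, part (i) of that lemma shows that $\tilde g$ has the same zeros in $Y$ as $\tilde f$, with the same local
degrees.
So the degree of $\tilde g$ on $\partial(D_1\x\dots\x D_r)$ is $o_f(e)=0$.
Change $g$ on the $D_i$ by the Local Disjunction Theorem.
A zero in $Y$ whose coordinates are mapped to $B$ must have one coordinate in each $D_i$, as a cell of $X$ has no repeated
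facets.
Thus we have removed all zeros in the orbit of $e$ and changed no others.
Repeat this for the remaining orbits.
\end{proof}

\begin{lemma}\label{l5}
If $o(X_\P)=0$, then there is a PL map $K\to\R^d$ such that every member of $\P$ is a fiber, and every other fiber has
fewer than $r$ points.
\end{lemma}

\begin{proof}
Let $f$ be given by Lemma \ref{l4} for $Y=X_\P$.
Consider one of its finitely many $r$-point fibers $\{x_1,\dots,x_r\}\notin\P$, and let $\sigma_i$ be the facet
containing $x_i$.
The cell $\sigma_1\x\dots\x\sigma_r$ does not lie in $X_\P$, so there are two cases.

Suppose that two of the facets, say $\sigma_1$ and $\sigma_2$, have a common edge (they may coincide).
Choose a point $a$ of this edge that lies in no member of $\P$ and has not been used before.
By (G3), $\{a\}$ is a fiber.
Join $x_1$ and $x_2$ to $a$ by arcs in $\sigma_1$ and $\sigma_2$.
These two arcs and the points $x_3,\dots,x_r$ form a union of $r-1$ spiders, which we take as one of the sets $\Gamma_j$.

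Otherwise some $A\in\P$ meets every $\sigma_i$.
Assign the fiber to one such $A$, and join each $x_i$ by an arc in $\sigma_i$ to a point of $A$.
For each $A\in\P$, the union of $A$ and the arcs of all fibers assigned to it is a union of spiders whose centers are
the points of $A$.
We take it as another of the sets $\Gamma_j$.

Since $m\ge3$ and $\dim\Sigma\le m-2$, all the arcs can be chosen so that their interiors are pairwise disjoint, avoid
$\Sigma$, and lie in the interiors of facets.
Then the $\Gamma_j$ are disjoint unions of fibers.
Apply Lemma \ref{l3}.
All $r$-fold points of $g$ lie in the interiors of the balls $B_j$.

Regard $B_j$ as the cone over $\partial B_j$, and on each component of $g^{-1}(B_j)$ replace $g$ by the cone over its
restriction to the frontier.
A point of $B_j$ other than the apex now has as many preimages as some point of $\partial B_j$, so fewer than $r$.
The preimage of the apex is the set of centers of the spiders of $\Gamma_j$.
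It has $r-1$ points in the first case and equals $A$ in the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Lemma \ref{l5} gives (c)$\Rightarrow$(b), and (b)$\Rightarrow$(a) is trivial.
Given an $r$-embedding $f$, let $\P$ consist of those fibers of $f$ that contain a vertex.
Suppose that $\tilde f$ has a zero $(x_1,\dots,x_r)$ in a cell of $X_\P$.
Two of the $x_i$ must coincide, so they are a vertex.
But then the fiber through this vertex meets all factors of the cell, a contradiction.
Hence $o(X_\P)=0$ by (O1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We check (c) for the trivial pattern.
Let $\varphi\colon X^{(n-1)}\to V\but0$ be equivariant, and let $H$ be a Sylow $p$-subgroup of $\Sr$.
As $r$ is not a power of $p$, the group $H$ is intransitive, so it fixes a nonzero vector of $V$.
Comparing $\varphi$ with the constant map to this vector, Lemma \ref{l2} gives $o(\varphi)=\delta u$ with
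$u\in C^{n-1}_H(X)$.
The sum of the translates of $u$ over $\Sr/H$ is an $\Sr$-equivariant cochain with coboundary $[\Sr:H]\,o(\varphi)$.
So for every prime $p$ the class $o(X)$ is annihilated by an integer prime to $p$, and hence $o(X)=0$.
\end{proof}

\section{Prime powers}

In this section $r\ge3$ is a prime power, and $L$ is the $m$-skeleton of the $(d+2)(r-1)$-simplex.
Recall that $L$ has no almost $r$-embedding in $\R^d$ \cite{Sa}, \cite{Vo}.

\begin{theorem}\label{t3}
There is a compact $m$-polyhedron that has no $r$-embedding in $\R^d$, although each of its triangulations has an almost
$r$-embedding in $\R^d$.
\end{theorem}

\begin{proof}
Take a map of $L$ that is generic for the trivial pattern, and glue together two points in each of its $r$-point fibers,
one fiber at a time.
The first polyhedron in this sequence has no $r$-embedding, and the last has one.
So there are an $m$-polyhedron $P$ with no $r$-embedding and points $a,b\in P$ such that $Q=P/\{a,b\}$ has an
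$r$-embedding.
Let $K$ be the wedge of $r-1$ copies of $Q$ at the glued point $w$.

Suppose that $K$ has an $r$-embedding.
Its fiber through $w$ has at most $r-2$ other points, so some copy of $Q$ contains none of them.
This copy yields a map of $P$ in which $\{a,b\}$ is a fiber and all other fibers have fewer than $r$ points.
As $r\ge3$, this is an $r$-embedding of $P$, a contradiction.

On the other hand, let $K'$ consist of $r-1$ disjoint copies of $Q$ whose glued points are joined by edges to a new vertex.
By Theorem \ref{t1}, $Q$ has a PL $r$-embedding.
Placing the copies far apart and the edges in general position, we get an $r$-embedding of $K'$.
Given a triangulation of $K$, choose a cone neighborhood $N$ of $w$ that meets only simplices containing $w$.
Collapse the inner half of $N$ onto the new edges, and stretch the outer half over $N$.
This gives a map $K\to K'$ whose fibers with more than one point lie in $N$.
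Among any $r$ points with the same image under $K\to K'\to\R^d$, two lie in $N$.
So the composition is an almost $r$-embedding.
\end{proof}

\begin{theorem}\label{t4}
For a fixed prime power $r\ge3$ and fixed $k\ge2$, it is NP-complete to decide whether a given $(r-1)k$-complex has an
$r$-embedding in $\R^{rk}$.
\end{theorem}

\begin{proof}
{\it Membership in NP.}
By the proof of Theorem \ref{t1}, we may assume in (c) that every member of $\P$ contains a vertex.
The complex $X_\P$ depends only on the open simplices containing the points of each member, so $\P$ has a short
description.
Given a cochain representing $o(X)$,%
\footnote{Take $o(\tilde f)$, where $f$ is linear on the barycentric subdivision of $K$.
Distinct coordinates of a point of $X$ are interior to distinct simplices of $K$.
So by the count in Lemma \ref{l1}, $\tilde f$ has no zeros in $X^{(n-1)}$ once the tuple of images of the vertices avoids
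polynomially many hypersurfaces of bounded degree.
Such an $f$, with integer coordinates of polynomial size, can be included in the certificate.
Checking it and computing the degree involve a bounded number of simplices for each cell.}
the condition $o(X_\P)=0$ is the solvability of a system of linear equations over the integers, which is decidable in
polynomial time.

\smallskip
{\it Preparation.}
Let $D$ be the deleted product of $L$.
The orbits of its $n$-cells are the sets of $r$ pairwise disjoint facets; we call them {\it $r$-sets}.
For a collection $E$ of $r$-sets, let $D_E$ be $D$ with the corresponding open $n$-cells removed.
Call $E$ {\it sufficient} if $o(D_E)=0$.
The collection of all $r$-sets is sufficient, and by Lemma \ref{l4} the empty collection is not.

For a set $T$ of pairs of disjoint facets, let $E(T)$ consist of the $r$-sets that contain a pair from $T$.
Adding pairs one at a time, we find a set $T$ and a further pair $\{\sigma,\sigma'\}$ such that $E(T)$ is not sufficient,
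but becomes so when $\{\sigma,\sigma'\}$ is added to $T$.
Call a nonempty set of facets {\it tame} if every pair of disjoint facets in it belongs to $T$.
Tame sets $\Theta_3,\dots,\Theta_r$ determine a {\it box}, the collection of all $r$-sets of the form
$\{\sigma,\sigma',\theta_3,\dots,\theta_r\}$ with $\theta_i\in\Theta_i$.
Since singletons are tame, $E(T)$ can be made sufficient by adding boxes.
Let $j\ge1$ be the least number of boxes needed, and fix such boxes $Q_1,\dots,Q_j$.
All this depends only on $r$ and $k$.

\smallskip
{\it The reduction.}
We reduce from satisfiability of formulas in which each clause has at most three literals, with distinct variables, and
two clauses share at most one variable.%
\footnote{To bring an instance of 3-SAT to this form, replace the occurrences of each variable by distinct new variables,
and tie these together by a cycle of implications of length at least three.}
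Let $\hat K$ be the disjoint union of copies $L_C$ of $L$, one for each clause $C$.
All points chosen below are distinct and interior to facets.
To {\it mark} a box in $L_C$ is to choose a {\it head}, consisting of a point in $\sigma$ and a point in $\sigma'$, and for
each $i=3,\dots,r$ an {\it $i$th tail}, consisting of one point in each facet of $\Theta_i$.
Form a quotient $K$ of $\hat K$ as follows.
\begin{enumerate}
\item For each $C$ and each orbit of $n$-cells of $X(L_C)$ not in $D_{E(T)}$, choose a point in each of the $r$ factors.
Two of the factors intersect or form a pair from $T$; glue their two points together.
\item In each $L_C$, mark each of $Q_1,\dots,Q_{j-1}$ once.
Shrink each of these heads and tails to a point.
\item In each $L_C$, mark $Q_j$ once for every literal of $C$.
For each variable $v$, shrink the union of all heads belonging to $v$ or $\neg v$ to a point $w_v$.
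For each literal and each $i$, shrink the union of all $i$th tails belonging to this literal to a point.
\end{enumerate}
A triangulation of $K$ can be written down in polynomial time.

\smallskip
{\it Suppose that the formula has a satisfying assignment.}
Let $\P$ be the pattern on $\hat K$ formed by the nonempty sets in the following list:
\begin{itemize}
\item the single vertices, and the $r$-point sets chosen in (1);
\item for each marking in (2), the union of its head and tails;
\item for each variable, the union of all its heads and all tails of its true literal;
\item for each false literal and each $i$, the union of its $i$th tails.
\end{itemize}
Every set that was shrunk lies in a member of $\P$, and the image of each member in $K$ has at most $r-1$ points.

The complex $X(\hat K)$ is the disjoint union of the $X(L_C)$ and a subcomplex whose cells have factors in at least two
copies.
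The latter has zero obstruction by (O1): send the copies to distinct points of $\R^d$.
Since $C$ has a true literal, every $n$-cell of $X_\P\cap X(L_C)$ lies in $D_{E(T)\cup Q_1\cup\dots\cup Q_j}$.
So $o(X_\P)=0$ by (O2), and the map given by Lemma \ref{l5} descends to an $r$-embedding of $K$.

\smallskip
{\it Suppose that $K$ has an $r$-embedding $f$.}
Fix a clause $C$, and let $f_C$ be the induced map of $L_C$.
For $x\in K$ let $\Theta(x)$ be the set of facets of $L_C$ that contain a preimage of $x$.
If $x$ comes from a head in $L_C$, then $\Theta(x)=\{\sigma,\sigma'\}$.
Otherwise $\Theta(x)$ is tame or empty.

Suppose that a closed $n$-cell of $D_{E(T)}$ contains a zero of $\tilde f_C$.
Its $r$ facets are covered by the sets $\Theta(x)$, where $x$ runs over a fiber of $f$.
This fiber has at most $r-1$ points, and a tame set contains at most one of the $r$ facets.
So the fiber consists of exactly one point coming from a head in $L_C$ and $r-2$ other points, each having a preimage in
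$L_C$.
Let us say that a fiber of this form {\it serves} $C$.
The cell then belongs to the box determined by the tame sets $\Theta(x)$ of the $r-2$ other points.

The closed cells of $D_{E(T)}$ that contain no zero of $\tilde f_C$ form an invariant subcomplex with zero obstruction,
by (O1).
By (O2) and the minimality of $j$, at least $j$ fibers serve $C$.
At most $j-1$ of them use a head from (2).
Hence $C$ has a variable $v$ such that the fiber through $w_v$ serves $C$.
Give $v$ the value that makes its literal in $C$ true.

These choices are consistent.
Indeed, if the same $v$ is chosen for $C\ne C'$, then the fiber through $w_v$ contains another point, since $r\ge3$.
This point has preimages in both $L_C$ and $L_{C'}$ and does not come from a head.
So it comes from the tails of a literal common to $C$ and $C'$.
As $v$ is the only common variable of these clauses, it occurs in them with the same sign.
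Thus the formula is satisfiable.
\end{proof}

\section{Discussion}

The two steps of Lemma \ref{l4} follow the scheme of \cite{MW}: finger moves realize coboundaries, and the $r$-fold
Whitney trick turns algebraic cancellation into geometric cancellation.
That extra double points do no harm when $k=2$ and $r\ge3$ was exploited in \cite{AMSW}.
The transfer argument in the proof of Theorem \ref{t2} is \"Ozaydin's \cite{Oz}; Lemma \ref{l2} allows it to be used for
the non-free action on $X$.
The coning in Lemma \ref{l5} is the trick of Penrose, Whitehead and Zeeman \cite{PWZ}, which removes local double points
in the classical case (see \cite{FKT}).

The difference for $r\ge3$ is that coning drags $r-2$ further sheets through the apex.
An edge offers infinitely many apexes, but a vertex can be used only once.
This is why $X$ retains the cells whose factors share single vertices, and why patterns appear in Theorem \ref{t1}.

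Theorem \ref{t2} answers Gromov's question for polyhedra and $k\ge2$; we make no claim about general compacta or about
$k=1$.
Almost $r$-embeddings have also been constructed in a range of dimensions beyond the critical one \cite{MW2}, \cite{AKS}.
The present argument does not extend to that range as it stands, since it uses the finiteness of the set of $r$-fold
points.

\end{document}
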